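# The minmod MUSCL scheme for nonconvex conservation laws: convergence with one inflection point, failure with two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the standard second-order minmod MUSCL scheme for $u_t+f(u)_x=0$, without any entropy fix or mesh-dependent slope bound. Time is either continuous or discretized by a strong stability preserving Runge–Kutta method of order at least two, with a small fixed CFL number. We prove convergence to the entropy solution for all BV data and all Lipschitz E-fluxes whenever $f$ has at most one inflection point. This covers the Buckley–Leverett and cubic fluxes. The result is sharp: for an increasing polynomial flux with two inflection points, the scheme converges at rate $O(h)$ to an entropy-violating shock.

## 1. Introduction

### 1.1 The scheme

Consider
$$u_t+f(u)_x=0,\qquad u(\cdot,0)=u_0, \tag{1.1}$$
where $u_0$ has bounded variation and takes values in a compact interval $I$. We assume that $f'$ is Lipschitz on $I$, with constant $K>0$.

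Let $g:I^2\to\mathbb R$ be $\Lambda$-Lipschitz in each variable and an *E-flux*:
$$g(v,v)=f(v),\qquad (w-v)\big(g(v,w)-f(k)\big)\le0\quad\text{for all $k$ between $v$ and $w$}.$$
Examples are the Godunov, Engquist–Osher and Lax–Friedrichs fluxes. So are the local Lax–Friedrichs and central-upwind fluxes, with speeds given by the extrema of $f'$ between $v$ and $w$.

On a uniform grid with cells $[x_{j-1/2},x_{j+1/2})$ of length $h$, put
$$\Delta_j=u_{j+1}-u_j,\qquad s_j=\operatorname{minmod}(\Delta_{j-1},\Delta_j).$$
Here minmod is the argument of smaller modulus if the signs agree, and $0$ otherwise. *Edge $j$* separates cells $j$ and $j+1$. Define
$$u_j^-=u_j+\tfrac12s_j,\qquad u_j^+=u_{j+1}-\tfrac12s_{j+1},\qquad L_j(u)=g(u_{j-1}^-,u_{j-1}^+)-g(u_j^-,u_j^+).$$
The *semi-discrete scheme* is $h\,\dot u_j=L_j(u)$.

The *fully discrete scheme* has time step $\tau=\lambda h$. One step $u\mapsto\hat u$ is given in Shu–Osher form [16] by
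$$u^{(0)}=u,\qquad u^{(i)}=\sum_{k<i}\pi_{ik}\big(u^{(k)}+\kappa_{ik}\lambda L(u^{(k)})\big),\qquad \hat u=u^{(S)}, \tag{1.2}$$
where $\pi_{ik},\kappa_{ik}\ge0$, $\sum_k\pi_{ik}=1$ and $\pi_{i,i-1}\kappa_{i,i-1}>0$. Define polynomials in $x=(x_0,\dots,x_{S-1})$ by
$$R_0=1,\qquad R_i(x)=\sum_{k<i}\pi_{ik}(1+\kappa_{ik}x_k)R_k(x),\qquad R=R_S.$$
We assume that the method has order at least two:
$$R(t,\dots,t)=e^t+O(t^3). \tag{1.3}$$
The usual SSP-RK2 (Heun) and SSP-RK3 methods qualify. The weights $b_k=\partial_kR(0)$ are positive and sum to $1$.

Let $u^h$ be the piecewise constant numerical solution. Its initial values are assumed to lie in $I$, to have total variation at most a fixed $V$, and to converge to $u_0$ in $L^1_{loc}$. Cell averages have these properties.

### 1.2 Previous results

The scheme is total variation diminishing, so subsequences converge to weak solutions [3]. The question is whether the limit is Kruzhkov's entropy solution [5].

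**Convex fluxes.** Osher [12] and Osher–Tadmor [13] proved convergence under additional restrictions on the slopes. Lions–Souganidis [9] and Yang [20] proved convergence of semi-discrete MUSCL schemes. Fully discrete results were obtained by:

- Yang [21], for exact evolution in small time;
- LeFloch–Liu [8], for a characteristic-based scheme and data with locally finitely many extrema;
- Popov–Trifonov [14], for the Nessyahu–Tadmor scheme;
- Jiang [4], for flux-limiter schemes.

All these results assume that $f$ is convex.

**Nonconvex fluxes.** The known theorems concern modified schemes. One can impose a mesh-dependent bound $|s_j|\le Ch^\gamma$, as in Vila [17]; this device is still in use [10]. One can also change the reconstruction, as in Bouchut–Bourdarias–Perthame [2], or switch locally to a first-order scheme, as in Qiu–Shu [15]. The recent damped Galerkin schemes of Wei–Shu [19] satisfy infinitely many entropy inequalities, but their convergence theorem for discontinuous solutions assumes strict convexity.

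Kurganov, Petrova and Popov [6] observed numerically that, for nonconvex fluxes, the plain minmod reconstruction gives the entropy solution where more compressive reconstructions fail. To my knowledge, convergence of the unmodified scheme for nonconvex fluxes has been neither proved nor disproved.

### 1.3 New results

We say that $f$ has *at most one inflection point* if $I$ is the union of two intervals on each of which $f'$ is monotone, not necessarily strictly. Below, $\lambda_0>0$ depends only on the Runge–Kutta method.

**Theorem 1.** *Suppose that $f$ has at most one inflection point. Then the semi-discrete scheme, and the fully discrete scheme with $\lambda\Lambda\le\lambda_0$, converge to the entropy solution of (1.1) as $h\to0$. The convergence is in $L^1_{loc}(\mathbb R)$, uniformly on bounded time intervals. The ratio $\lambda$ may be fixed or may depend on $h$.*

I am not aware of an earlier proof of the Runge–Kutta statement even for Burgers' equation.

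**Theorem 2.** *Let $f:[0,1]\to[0,1]$ be nondecreasing, with $f(0)=0$, $f(1)=1$ and*
$$f(u)\ge\min(6u,\,0.52)\ \text{ on }[0,1],\qquad f(u)\ge1-\tfrac1{40}(1-u)\ \text{ on }[\tfrac23,1]. \tag{1.4}$$
*Use the upwind flux $g(v,w)=f(v)$ and the cell averages of $u_0=\mathbf 1_{x>0}$, with any position of the grid. Then the semi-discrete scheme, and the fully discrete scheme with $\lambda\Lambda\le\lambda_0$, satisfy*
$$\|u^h(\cdot,t)-\mathbf 1_{x>t}\|_{L^1(\mathbb R)}\le2h\qquad\text{for all }t\ge0.$$
*There is a polynomial $f$ satisfying these hypotheses, with $f'>0$ and exactly two inflection points in $(0,1)$, for which $\mathbf 1_{x>t}$ is not an entropy solution.*

For increasing $f$, the Godunov, Engquist–Osher and central-upwind fluxes all equal the upwind flux. So the behaviour observed in [6] holds for one inflection point and fails in general.

### 1.4 Method

We use the key idea of LeFloch and Liu [8], which has its origin in Yang's work [20]: follow an extremum of the numerical solution, and sum a discrete entropy balance over the region on one side of its path.

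In [8], the quadratic entropy and the convexity of $f$ then determine the sign of a jump. We use instead the entropy $-\log(u-\alpha+2\delta)$, which becomes singular at the tracked minimum value $\alpha$ as $\delta\to0$. Its numerical production is bounded independently of $\delta$ (Section 3). A shock that outran the characteristic speed $f'(\alpha)$ would require a production of order $\log(1/\delta)$. This gives Lax-type inequalities [7] for every flux (Section 4). With one inflection point, they imply the full entropy condition.

## 2. Preliminaries

In Sections 2–4 we rescale time so that $\Lambda=1$, and we decrease $\lambda_0$ finitely many times. In Sections 2 and 3, the constants $c,C>0$ and those in $O(\cdot)$ depend only on the Runge–Kutta method.

The numbers $u_j,\ u_j^-,\ (u_j+u_{j+1})/2,\ u_j^+,\ u_{j+1}$ are in monotone order. Hence $J_j=u_j^+-u_j^-$ lies between $0$ and $\Delta_j$. The E-flux property gives
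$$g(u_j^-,u_j^+)=f(u_j^-)-d_j^-J_j=f(u_j^+)-d_j^+J_j,\qquad d_j^\pm\in[0,1].$$
The difference $d_j^+-d_j^-$ is the mean of $f'$ between $u_j^-$ and $u_j^+$. The same identity for arbitrary states shows that $|f'|\le1$. If $J_j=0$, we take $d_j^\pm$ to be the positive and negative parts of $f'(u_j^-)$.

Let $c_j$ be the mean of $f'$ between $u_j-s_j/2$ and $u_j+s_j/2$. Then
$$L_j=-c_js_j-d_{j-1}^+J_{j-1}+d_j^-J_j. \tag{2.1}$$
Write $s_j$ as a multiple of $\Delta_{j-1}$ if $c_j\ge0$, and of $\Delta_j$ otherwise. This gives
$$L_j=-C_{j-1}^+\Delta_{j-1}+C_j^-\Delta_j,\qquad 0\le C_j^\pm\le2.$$
For $\mu\le1/4$, the Euler step $u+\mu L(u)$ is therefore a three-point convex combination. By Harten's lemma [3], it preserves monotonicity and does not increase the total variation. We obtain the following facts.

**(P1)** All stages take values in $I$ and have total variation at most $V$.

**(P2)** Each $u_j^{(i)}$ is a convex combination of the $u_k$ with $|k-j|\le S$. The weight of $u_j$ is at least $1-C_1\lambda\ge\frac12$.

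**(P3)** For $m\le n$, the value $u_j^n$ is a convex combination of the $u_k^m$. The cells with $h|k-j|\ge\rho$ have total weight at most $2\exp\big((5(n-m)\tau-\rho)/h\big)$.

To see (P3), put $\varphi_k=\cosh(k-j)$. The stochastic matrix of an Euler step maps $\varphi$ to at most $(1+4\mu)\varphi$. That of a full step maps it to at most $R(4\lambda,\dots,4\lambda)\varphi\le e^{5\lambda}\varphi$. Now apply Markov's inequality.

Our class of schemes is invariant under two symmetries:
$$\begin{aligned}&x\to-x:&& f\to-f,&& g(v,w)\to-g(w,v);\\ &u\to-u:&& f(v)\to-f(-v),&& g(v,w)\to-g(-v,-w).\end{aligned}\tag{2.2}$$
It is also invariant under translations of $u$.

## 3. A logarithmic entropy inequality

Fix integers $p\le q$ and a number $a\in[-1,1]$. Assume:

**(H)** The values $u_j$, $p-S-5\le j\le q+S+5$, lie in an interval $I'\subset I\cap(0,\infty)$ on which $|f'(v)-a|\le Kv$.

**Proposition 3.** *Under (H), for $\lambda\le\lambda_0$,*
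$$\sum_{j=p}^q\log\frac{\hat u_j}{u_j}\ \ge\ -C\lambda(1+KV)-\lambda a\begin{cases}\log(u_q/u_{p-1}),&a\ge0,\\ \log(u_{q+1}/u_p),&a<0.\end{cases}$$

The error term does not depend on how close $u$ is to $0$. By (2.2) we may assume $a\ge0$. The estimates of Section 3.1 use only that $u_j\in I'$ for $p-5\le j\le q+5$. By (P2), they apply to every stage.

### 3.1 The spatial operator

On edge $j$, let $M$ and $m$ be the larger and the smaller of $u_j,u_{j+1}$. Put
$$r_j=\frac{\Delta_j}{M},\quad \theta_j=\frac{s_j}{u_j},\quad e_j=K|\Delta_j|,\quad P_j=\frac{d_j^-J_j}{u_j},\quad Q_j=-\frac{d_j^+J_j}{u_{j+1}}.$$
Positivity gives $|r_j|,|\theta_j|\le1$ and $P_j,Q_j\ge-1$. By (2.1),
$$\ell_j:=L_j/u_j=-c_j\theta_j+P_j+Q_{j-1}\ge-3.$$
By (H),
$$|(c_j-a)\theta_j|\le e_j,\qquad |d_j^+-d_j^--a|\le KM. \tag{3.1}$$

Call edge $j$ a *cliff* if $u_j>128u_{j+1}$. Define
$$\nu_j=\begin{cases}\min(1,Q_j)&\text{on a cliff},\\ \min(1,d_j^-|J_j|/m)&\text{otherwise}.\end{cases}$$
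Then $\nu_j\le\min(1,|\Delta_j|/m)\le2|r_j|$. We measure dissipation by the bounded quantity
$$D_j=a|r_j|^3+a(|r_j|+|r_{j-1}|)\,|r_j-r_{j-1}|+\nu_j|r_j|.$$
Finally, set
$$\psi_N(x)=\min(x,N)+\log\big(1+\tfrac12(x-N)_+\big),\qquad\psi=\psi_{131},\qquad y_j=\min(\ell_j,131).$$

**Lemma 4.**

(a) $\displaystyle\sum_{j=p}^q\psi(\ell_j)\ge-a\log\frac{u_q}{u_{p-1}}+c\sum_{j=p}^qD_j-C(1+KV)$.

(b) $|y_j|\le C(a+\nu_{j-1}+\nu_j+e_{j-1}+e_j)$.

(c) *If $|r_i|\le\frac12$ for $j-2\le i\le j$, then $y_j=\ell_j$ and*
$$|\ell_j+ar_j|\le C\sum_{i=j-2}^j(ar_i^2+\nu_i+e_i)+Ca\sum_{i=j-1}^j|r_i-r_{i-1}|.$$

*Proof.* **Step 1: the linear upwind part.** Let
$$\Gamma_j=\log\frac{u_{j+1}}{u_j}-\frac{\theta_j+\theta_{j+1}}2-\frac{J_j}{u_{j+1}},\qquad H_j=|r_j|(|r_j|-|\theta_j|),\qquad G_j=\frac{H_j}2+\frac{|r_j|^3}6.$$
Note that $G_j\le1$. We claim that $\Gamma_j\ge G_j$. If $r=r_j\ge0$, then $\theta_j\ge0$ and
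$$\Gamma_j=-\log(1-r)-r-\tfrac12\theta_jr\ge G_j.$$
If $\rho=-r_j>0$, then $-\rho\le\theta_j\le0$ and
$$\Gamma_j=\log(1-\rho)+\Big(1-\frac{|\theta_j|}2\Big)\frac\rho{1-\rho}=\sum_{n\ge3}\Big(\frac12-\frac1n\Big)\rho^n+\frac{\rho(\rho-|\theta_j|)}{2(1-\rho)}\ge G_j.$$

**Step 2: the sum of the $G_j$.** Let $r^\pm$ denote the positive and negative parts of $r$. The definition of minmod gives
$$|\theta_j|\le\min\Big(r_{j-1}^+,\frac{r_j}{1-r_j}\Big)\ \text{ if }r_j>0,\qquad |\theta_j|\le\min\Big(r_j^-,\frac{r_{j-1}^-}{1-r_{j-1}^-}\Big)\ \text{ if }r_j<0.$$
We use $x(x-y)\ge\frac12(x^2-y^2)$ and $\min(1,\frac t{1-t})\le t+2t^2$ for $0\le t<1$. They yield two bounds:
$$H_j\ge\tfrac12\big((r_j^+)^2-(r_{j-1}^+)^2\big),\qquad H_j\ge\tfrac12\sum_\pm\big((r_j^\pm)^2-(r_{j-1}^\pm)^2\big)_+-2|r_j|^3.$$
Sum over an interval of indices. The first bound gives $\sum H_j\ge-\frac12$. Since $t_+=(|t|+t)/2$, the second gives
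$$\sum H_j\ge\tfrac18\sum(|r_j|+|r_{j-1}|)|r_j-r_{j-1}|-2\sum|r_j|^3-\tfrac12.$$
Combining these with weights $\frac{11}{12}$ and $\frac1{12}$, we obtain
$$\sum G_j\ge\tfrac1{192}\sum(|r_j|+|r_{j-1}|)|r_j-r_{j-1}|+\tfrac1{12}\sum|r_j|^3-\tfrac14. \tag{3.2}$$

**Step 3: one edge.** We prove that
$$T_j:=a\log\frac{u_{j+1}}{u_j}-a\frac{\theta_j+\theta_{j+1}}2+\min(P_j,2)+\psi_{128}(Q_j)\ \ge\ aG_j+\tfrac14\nu_j|r_j|-Ce_j. \tag{3.3}$$
We drop the index $j$.

*Case 1: $u_{j+1}\ge u_j$.* Here $Q\le0$, and (3.1) gives $Q=-(a+d^-)J/M+O(e)$. Thus
$$T=a\Gamma+\min(P,2)-P(1-r)+O(e).$$
Since $P(1-r)=d^-J/M\le1$, we have $\min(P,2)-P(1-r)\ge\min(Pr,1)\ge\nu r$.

*Case 2: $u_{j+1}<u_j\le128u_{j+1}$.* Here $P=-d^-|J|/M$, $Q\le128$ and $Q=(a+d^-)|J|/m+O(e)$. Thus
$$T=a\Gamma+|r|\,d^-|J|/m+O(e),$$
which gives (3.3).

*Case 3: a cliff.* Here $KM\le2e$ and $\theta_j,\theta_{j+1}\le0$. By (3.1),
$$0\le-P\le d^+|J|/M+KM\le\min(1,Q/128)+2e.$$
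It therefore suffices to show that
$$\psi_{128}(Q)\ge\min(1,Q/128)+\tfrac14\min(1,Q)+a\big(1+\log(M/m)\big)-Ce. \tag{3.4}$$
If $a\le128Km$, then $a(1+\log(M/m))\le128KM\le256e$, and (3.4) follows.

Otherwise put $M'=\min(M,a/K)$ and $t=M'/m>128$. Since $a\log(M/M')\le KM$, we may replace $M/m$ by $t$ in (3.4). We have
$$u^+\le\tfrac32m\le\tfrac12M'\le u^-,$$
and $f'\ge a/2$ on $[u^+,M'/2]$. The E-flux property gives
$$mQ=g(u^-,u^+)-f(u^+)\ge f(M'/2)-f(u^+)\ge aM'/8.$$
Thus $at\le8Q$. If $Q\le128$, then $a(1+\log t)\le at/16\le Q/2$, and (3.4) holds. If $Q>128$, then $a(1+\log t)\le2+\log(8Q)$, while $\psi_{128}(Q)\ge128+\log(Q/128)$. Again (3.4) holds.

**Step 4: conclusion.** The function $\psi_N(x)$ is nondecreasing in $N$ and in $x$, and $\psi_{N+t}(x+t)=\psi_N(x)+t$. Taking $t=-c_j\theta_j+\min(P_j,2)\le3$, we find
$$\psi(\ell_j)\ge-a\theta_j-e_j+\min(P_j,2)+\psi_{128}(Q_{j-1}).$$
Consequently
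$$\sum_{j=p}^q\psi(\ell_j)\ge\sum_{j=p-1}^{q-1}T_j-a\log\frac{u_q}{u_{p-1}}-C(1+KV).$$
Now (3.2) and (3.3) give (a).

In each case of Step 3, the formulas for $P$ and $Q$ show that
$$\min(|P|,1)+\min(|Q|,1)\le C(a+\nu+e).$$
Together with $|c_j\theta_j|\le a+e_j$, this gives (b).

In (c) there are no cliffs, $|\ell_j|\le3$, and
$$\ell_j=-a\,\frac{\Delta_{j-1}+\frac12(s_j-s_{j-1})}{u_j}+O(\nu_{j-1}+\nu_j+e_{j-1}+e_j).$$
For $j-2\le i\le j$ we have $\Delta_i/u_j=r_i+O(r_{j-2}^2+r_{j-1}^2+r_j^2)$. Minmod is Lipschitz and homogeneous, and $\operatorname{minmod}(r,r)=r$. This gives (c). ∎

### 3.2 The time step

A superscript $k\in\{0,\dots,S-1\}$ now denotes a quantity computed from the stage $u^{(k)}$. By (1.2),
$$u_j^{(i)}=u_j\,R_i(\lambda\ell_j^0,\dots,\lambda\ell_j^{S-1}). \tag{3.5}$$
Write $\mathbf y_j=(y_j^k)_k$ and $\operatorname{osc}\mathbf y_j=\max_ky_j^k-\min_ky_j^k$. The vector $\mathbf y_j$ is bounded. Put
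$$\mathcal D_j=\sum_k\sum_{i=j-2}^{j+1}(D_i^k+e_i^k).$$

**Lemma 5.** *For $p\le j\le q$, we have $|\mathbf y_j|\operatorname{osc}\mathbf y_j+|\mathbf y_j|^3\le C\mathcal D_j$.*

*Proof.* Let $\rho,\nu,e$ be the maxima of $|r_i^k|,\nu_i^k,e_i^k$ over all $k$ and $j-2\le i\le j+1$. Let $\omega$ be the maximum of $|r_i^k-r_{i-1}^k|$ over all $k$ and $j-1\le i\le j+1$. Then
$$a\rho^3+a\omega^2+\nu^2+e\le C\mathcal D_j. \tag{3.6}$$
If $e>1$, the claim is trivial. If $e\le1$ and $\rho>\frac12$, then $a\le C\mathcal D_j$, and Lemma 4(b) gives $|\mathbf y_j|^2\le C\mathcal D_j$, which suffices.

Now assume $e\le1$ and $\rho\le\frac12$. Put
$$E=\omega+\rho^2+\nu+e,\qquad F=aE+\nu+e\le2E.$$
By (3.6), $aE^2+F^2\le C\mathcal D_j$. By Lemma 4(c), $\ell_i^k=-ar_i^k+O(F)$ for $i=j,j+1$. In particular $|\ell_{j+1}^k-\ell_j^k|\le CE$.

The number $r_j$ equals $\operatorname{sgn}(t)(1-\exp(-|t|))$ at $t=\log(u_{j+1}/u_j)$, and this is a 1-Lipschitz function of $t$. Hence (3.5) gives $|r_j^k-r_j^0|\le CE$. All the $r_i^k$ under consideration are therefore within $CE$ of one another, and $\rho\le|r_i^k|+CE$ for each of them.

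Apply this at the indices where $\omega$ and $\nu$ are attained. We get $a\rho(\omega+\nu)\le C\mathcal D_j+CaE^2$, and hence $a\rho E\le C\mathcal D_j$.

Finally, $y_j^k=-ar_j^0+O(F)$. So the quantity to be estimated is at most $C(a\rho F+F^2+a\rho^3)\le C\mathcal D_j$. ∎

*Proof of Proposition 3.* Put $z_j^k=\ell_j^k-y_j^k\ge0$ and $Z_j=\frac12\sum_kb_kz_j^k$. For small $\lambda$, the polynomial $z\mapsto R(\lambda\mathbf y_j+\lambda z)$ has nonnegative coefficients. Also $\partial_kR(\lambda\mathbf y_j)\ge\frac12b_kR(\lambda\mathbf y_j)$. Thus
$$\hat u_j/u_j\ge R(\lambda\mathbf y_j)(1+\lambda Z_j). \tag{3.7}$$

By (1.3), the quadratic Taylor term of $\log R$ at $0$ vanishes on the diagonal. It is therefore $O(|x|\operatorname{osc}x)$. Lemma 5 gives
$$\log R(\lambda\mathbf y_j)\ge\lambda\sum_kb_ky_j^k-C\lambda^2\mathcal D_j.$$
By concavity,
$$\log(1+\lambda Z_j)\ge\lambda\log(1+Z_j)\ge\lambda\sum_kb_k\log(1+z_j^k/2).$$
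Hence
$$\log\frac{\hat u_j}{u_j}\ge\lambda\sum_kb_k\psi(\ell_j^k)-C\lambda^2\mathcal D_j. \tag{3.8}$$

At $j=q$ we need a variant. Let $W=\log(\hat u_q/u_q)$. By (3.7) and concavity, for $\lambda\le\frac12$,
$$(1-\lambda)W\ge\tfrac12\log(1+\lambda Z_q)-C\lambda\ge\lambda\log(1+Z_q/2)-C\lambda\ge\lambda\sum_kb_k\psi(\ell_q^k)-C\lambda.$$
Since $u_q^{(i)}\ge\frac12\pi_{i,i-1}u_q^{(i-1)}$, we also have $-\log2\le\log(u_q^{(k)}/u_q)\le W+C$. As $0\le a\le1$, it follows that
$$W\ge\lambda\sum_kb_k\Big(\psi(\ell_q^k)+a\log\frac{u_q^{(k)}}{u_q}\Big)-C\lambda. \tag{3.9}$$

Add (3.9) to the sum of (3.8) over $p\le j<q$, and apply Lemma 4(a) to every stage. Since all $b_k>0$ and the $D_j^k$ are bounded,
$$\sum_{j=p}^q\log\frac{\hat u_j}{u_j}\ge-\lambda a\sum_kb_k\log\frac{u_q}{u_{p-1}^{(k)}}+(c\lambda-C\lambda^2)\sum_k\sum_{j=p}^qD_j^k-C\lambda(1+KV).$$
The middle term is nonnegative for $\lambda\le\lambda_0$, and $u_{p-1}^{(k)}\ge u_{p-1}/2$ by (P2). ∎

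## 4. Tracking the minimum

### 4.1 Regular jump points

Consider the fully discrete scheme along a sequence $h\to0$, with arbitrary $\lambda=\lambda_h\le\lambda_0$. We use (P1), the bound $\sum_j|\hat u_j-u_j|\le C\lambda V$, Helly's theorem and the Lax–Wendroff argument. They give a subsequence converging in $L^1_{loc}$, locally uniformly in time, to a weak solution $u\in BV_{loc}$. This solution attains its initial data in $L^1_{loc}$.

Passing to a further subsequence, the space-time measures $\mu_h=|\partial_xu^h|$ converge weakly-$*$ to a Radon measure $\mu$. All limits in $h$ are taken along this subsequence.

We use two standard facts [1, §§2.4, 3.7].

- Up to an $\mathcal H^1$-null set, the jump set of $u$ is covered by countably many $C^1$ curves $\Sigma$, whose normals agree $\mathcal H^1$-a.e. with the jump normals.
- For $\mathcal H^1$-a.e. $z\in\Sigma$, we have $\mu(B_r(z)\setminus\Sigma)=o(r)$.

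Call a jump point $z$ with $t>0$ *regular* if both properties and the Rankine–Hugoniot relation hold there. Almost every jump point is regular. At a regular point, $u$ has left and right traces $u_L\ne u_R$, and the tangent to $\Sigma$ has speed
$$\sigma=\frac{f(u_R)-f(u_L)}{u_R-u_L}\in[-1,1].$$

The numerical solution might carry thin spikes that are invisible in the $L^1$ limit. We therefore define
$$\alpha=\lim_{r\to0}\liminf_{h\to0}\inf_{B_r(z)}u^h,\qquad\beta=\lim_{r\to0}\limsup_{h\to0}\sup_{B_r(z)}u^h.$$
Both numbers lie in $I$, and both traces lie in $[\alpha,\beta]$.

**Proposition 6.** *No assumption on the inflection points of $f$ is made here. At every regular jump point,*
$$f'(\alpha)\ge\sigma\ge f'(\beta)\ \text{ if }u_L<u_R,\qquad f'(\beta)\ge\sigma\ge f'(\alpha)\ \text{ if }u_L>u_R.$$

*Proof.* By the symmetries (2.2), all four inequalities follow from the implication
$$\alpha<u_R\ \Longrightarrow\ \sigma\le f'(\alpha). \tag{4.1}$$
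Move $z$ to the origin and put $a=f'(\alpha)$. Fix $0<\delta<\min(\frac14,\frac12(u_R-\alpha))$. In this proof, $C$ may also depend on $K$, $V$, $|I|$ and $u_R-\alpha$. It does not depend on $\delta$, $r$, $h$ or $\lambda$.

**Step 1: a window.** Let
$$\Omega_r=\{(x,t):-r\le t\le-r/2,\ \ \sigma t+\delta r\le x\le20r\}.$$
For small $r$, this compact set does not meet $\Sigma$. So we can fix $r$ such that
$$\mu(\Omega_r)+\frac1r\iint_{\Omega_r}|u-u_R|<\frac{\delta r}4,$$
and such that $u^h\ge\alpha-\delta$ on $B_{30r}$ for all small $h$.

For small $h$, the displayed inequality also holds for $\mu_h$ and $u^h$. On an interval, the supremum of a function is at most its variation plus its mean. Hence there is $t_1\in[-r,-r/2]$ with
$$|u^h(x,t_1)-u_R|\le\delta/2\qquad\text{for }\sigma t_1+\delta r\le x\le20r. \tag{4.2}$$
By the definition of $\alpha$, there are arbitrarily small $h$ for which
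$$u^h(x_2,t_2)\le\alpha+\delta/2\qquad\text{at some }(x_2,t_2)\in B_{\delta r}. \tag{4.3}$$

Fix such an $h\le\delta r$, sufficiently small. Let $n_1,n_2$ be the time levels corresponding to $t_1,t_2$. Then $(n_2-n_1)\tau=|t_1|+O(\delta r)$, and $(n_2-n_1)\tau\le5r/4$. Let $N_\pm$ be the cells containing $\pm10r$, and put
$$v_j^n=u_j^n-\alpha+2\delta.$$
All values of $v$ used below are at least $\delta$.

Apply (P3) with $\rho=6.5r$ to (4.2) and (4.3). For every $n_1\le n\le n_2$ we obtain:

(i) $v_j^n\ge u_R-\alpha+\delta>3\delta$ whenever $|j-N_+|\le S+1$;

(ii) $v_j^n\le3\delta$ for some $j\in[N_-,N_+]$.

Moreover, $|f'(w)-a|\le K(w-\alpha+2\delta)$ for all $w\in I$ with $w\ge\alpha-\delta$. So $v^n$, with the translated flux, satisfies (H) on every subinterval of $[N_-,N_+]$.

**Step 2: the path.** At each time level define
$$X=\max\{j\in[N_-,N_+]:v_j\le3\delta\},\qquad m_j=\min_{j\le i\le N_+}v_i,\qquad \tilde v_j=\begin{cases}m_j,&j\le X,\\ v_j,&j\ge X.\end{cases}$$
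The two definitions agree at $j=X$. The sequence $m_j$ is nondecreasing, and $\tilde v_j\ge m_j$. Thus $\tilde v$ keeps the solution to the right of the path $X$, and is within $2\delta$ of a constant to its left.

Let primes denote the next time level. We claim that
$$\sum_{j=N_-}^{N_+}\log\frac{\tilde v_j'}{\tilde v_j}\ge-\lambda a\log\frac1\delta-C\lambda. \tag{4.4}$$
Put $p=\max(X,X')$. We split the sum into three parts.

*Indices $j<p$ with $j\le X$.* By (P2) and (i),
$$\tilde v_j'\ge m_j'\ge m_j-C_1\lambda(m_j-m_{j-S}).$$
The sum of $m_j-m_{j-S}$ over $N_-\le j\le X$ is at most $2S\delta$. The logarithm is $1/\delta$-Lipschitz on $[\delta,\infty)$. So these indices contribute at least $-C\lambda$.

*Indices $X<j<p$.* These occur only if $X'>X$. By (P2) and (i), $X'\le X+S$.

Every cell $j\in(X,X']$ has some stage value $v_j^{(i)}\le3\delta$, with $0\le i\le S$. Suppose not. All stage values at $N_++1$ exceed $3\delta$, by (i) and (P2). Euler steps are three-point convex combinations, so by induction every stage would exceed $3\delta$ throughout $[j,N_++1]$. This contradicts $v'_{X'}\le3\delta$.

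By (P2), it follows that for $X<j\le X'$,
$$v_j\le\frac{3\delta}{1-C_1\lambda}\le6\delta,\qquad m_j'\ge3\delta(1-C_1\lambda).$$
Each of these at most $S$ indices therefore contributes at least $-C\lambda$.

*Indices $j\ge p$.* Here $\tilde v_j=v_j$ and $\tilde v_j'=v_j'$, so we apply Proposition 3 with $q=N_+$. We have $v_{p-1}\ge\delta$, and $v_p\le6\delta$ whether $p=X$ or $p=X'$. The values $v_q,v_{q+1}$ lie between $u_R-\alpha$ and $|I|+1$. For either sign of $a$, the contribution is at least $-\lambda a\log(1/\delta)-C\lambda$.

This proves (4.4).

**Step 3: comparison of speeds.** Let
$$\Phi^n=h\sum_{j=N_-}^{N_+}\log(\tilde v_j^n/\delta).$$
All terms in this sum are nonnegative. Summing (4.4) in time and using $\delta\log(1/\delta)\le1$, we get
$$\Phi^{n_2}-\Phi^{n_1}\ge-a|t_1|\log(1/\delta)-Cr.$$
By (4.2), at level $n_1$ we have $\tilde v_j=v_j\ge u_R-\alpha$ to the right of $\sigma t_1+\delta r$. Hence
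$$\Phi^{n_1}\ge(10r+\sigma|t_1|)\log(1/\delta)-Cr.$$
By (4.3), at level $n_2$ we have $\tilde v_j\le3\delta$ to the left of $-\delta r$. Hence
$$\Phi^{n_2}\le10r\log(1/\delta)+Cr.$$
Since $|t_1|\ge r/2$, these three inequalities give $\sigma-a\le C/\log(1/\delta)$. Letting $\delta\to0$ proves (4.1). ∎

### 4.2 Proof of Theorem 1

By Vol'pert's theory [18], a BV weak solution satisfies all entropy inequalities if Oleinik's chord condition [11] holds at $\mathcal H^1$-a.e. jump point. This condition says that, between the traces, the graph of $f$ lies above its chord if $u_L<u_R$, and below it if $u_L>u_R$.

Suppose that it fails at a regular point with $u_L<u_R$. The mean value theorem gives $u_L<k_1<k_2<u_R$ with $f'(k_1)<\sigma<f'(k_2)$. By Proposition 6,
$$f'(\alpha)>f'(k_1),\qquad f'(k_1)<f'(k_2),\qquad f'(k_2)>f'(\beta),$$
where $\alpha<k_1<k_2<\beta$. This is impossible if $f'$ has at most two intervals of monotonicity. If $u_L>u_R$, the same argument applies with the inequalities for $f'$ reversed.

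So every subsequence has a further subsequence converging to an entropy solution. By Kruzhkov's uniqueness theorem [5], the whole family converges.

It remains to treat the semi-discrete scheme. The operator $L$ is Lipschitz in the supremum norm. For fixed $h$, the Heun approximations therefore converge to the semi-discrete solution as $\lambda\to0$, uniformly in $j$ and locally uniformly in time. Choose $\lambda_h\le\lambda_0$ so that the two differ by at most $h$ for $t\le1/h$. Then apply the fully discrete result. ∎

## 5. Proof of Theorem 2

We construct a travelling barrier for the primitive of the numerical solution. Passing to the primitive is the viewpoint of Lions and Souganidis [9]. Rescale $x$ and $t$ so that $h=1$. Note that $\Lambda\ge1$, so $\lambda\le\lambda_0$.

### 5.1 The barrier

Define
$$B(\xi)=\begin{cases}\frac1{10}e^{5\xi+2},&\xi\le-\frac25,\\[2pt] \frac3{10}+\frac\xi2,&|\xi|\le\frac25,\\[2pt] \xi+\frac1{10}e^{2-5\xi},&\xi\ge\frac25,\end{cases}\qquad\qquad\omega=\min(B',1-B').$$
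The function $B$ is convex and $C^1$, and it satisfies
$$B(\xi)\ge\xi_+,\qquad B(\xi)=\xi+B(-\xi),\qquad B'\le5B.$$
Moreover $B''\le5\omega$ almost everywhere, and $\omega(\xi+t)\le e^{5|t|}\omega(\xi)$. Put
$$W_0=B(\xi)-B(\xi-1),\qquad W_1=\frac{3B(\xi)-4B(\xi-1)}2,\qquad W_2=\frac{\xi+1-B(\xi-1)}2,$$
and let $W=\max(W_0,\min(W_1,W_2))$. Then $W\in[0,1]$.

**Lemma 7.** *For all $\xi$, we have $f(W(\xi))\ge B'(\xi)+\omega(\xi)/25$.*

*Proof.* For $\xi\le\frac25$, the right side equals $1.04B'\le0.52$. If $\xi\le-\frac25$, then
$$6W_0=6(1-e^{-5})B\ge5.2B=1.04B'.$$
Since $W_0$ is nondecreasing, $6W_0\ge0.52$ for $|\xi|\le\frac25$. So the first condition in (1.4) proves the lemma for $\xi\le\frac25$.

Now let $\xi\ge\frac25$. We first show that $W\ge\frac23$. At $\xi=\frac25$,
$$W_1=\tfrac34-\tfrac1{5e}>\tfrac23,\qquad W_2=\tfrac7{10}-\tfrac1{20e}>\tfrac23.$$
The function $W_2$ is increasing. The function $W_1$ is increasing on $[\frac25,\frac75]$, because

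- on $[\frac25,\frac12]$ we have $3B'(\xi)\ge\frac32>2e^{-1/2}\ge4B'(\xi-1)$;
- on $[\frac12,\frac75]$ we have $3B'(\xi)\ge3(1-\frac12e^{-1/2})>2\ge4B'(\xi-1)$.

For $\xi\ge\frac75$ we have $W_0\ge W_0(\frac75)\ge0.9$. Hence $W\ge\frac23$ for all $\xi\ge\frac25$.

Next,
$$1-W\le1-W_0=B(1-\xi)-B(-\xi)\le e^5B(-\xi)=e^5\omega(\xi)/5.$$
By (1.4), $1-f(W)\le e^5\omega/200<\frac{24}{25}\omega$. Since $B'=1-\omega$ here, the lemma follows. ∎

### 5.2 Invariance

Call $u$ a *front at time $t$* if it is nondecreasing, equals $0$ far to the left and $1$ far to the right, and its primitive $A_j=\sum_{i\le j}u_i$ equals $\xi_j:=x_{j+1/2}-t$ for large $j$. For a front,
$$A_j=\xi_j+\sum_{i>j}(1-u_i)\ge\xi_j. \tag{5.1}$$
Call the front *sharp* if $A_j\le B(\xi_j)$ for all $j$. The initial data form a sharp front at time $0$, because $A_j=(\xi_j)_+$.

An Euler step of length $\mu$, with $\mu\Lambda\le\frac14$, maps a front at time $t$ to a front at time $t+\mu$. It replaces $A_j$ by $A_j-\mu f(u_j^-)$, where
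$$u_j^-=\min\Big(\frac{3u_j-u_{j-1}}2,\frac{u_j+u_{j+1}}2\Big)\ge u_j.$$

Suppose that the front is sharp, and put $\varepsilon=B(\xi_j)-A_j\ge0$. Then $u_j=A_j-A_{j-1}\ge W_0(\xi_j)-\varepsilon$. Using $u_{j-1}\le A_{j-1}$ and (5.1), we also find
$$\frac{3u_j-u_{j-1}}2\ge\frac{3A_j-4A_{j-1}}2\ge W_1(\xi_j)-\frac32\varepsilon,\qquad\frac{u_j+u_{j+1}}2=\frac{A_{j+1}-A_{j-1}}2\ge W_2(\xi_j).$$
Thus $u_j^-\ge W(\xi_j)-\frac32\varepsilon$. Since $f$ is nondecreasing and $\Lambda$-Lipschitz, Lemma 7 gives
$$A_j-\mu f(u_j^-)\le B(\xi_j)-\mu\Big(B'(\xi_j)+\frac{\omega(\xi_j)}{25}\Big). \tag{5.2}$$

Define the stage times by $\gamma_0=0$ and $\gamma_i=\sum_k\pi_{ik}(\gamma_k+\kappa_{ik})$. Then $\gamma_S=1$, and $u^{(i)}$ is a front at time $t+\gamma_i\lambda$. We show by induction on $i$ that it is sharp.

Put $\zeta_k=\xi_j-\gamma_k\lambda$. Apply (5.2) to the earlier stages and expand about $\zeta_i$:
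$$\begin{aligned}A_j^{(i)}&\le\sum_{k<i}\pi_{ik}\Big[B(\zeta_k)-\kappa_{ik}\lambda\Big(B'(\zeta_k)+\frac{\omega(\zeta_k)}{25}\Big)\Big]\\&\le B(\zeta_i)-\frac\lambda{25}\,\omega(\zeta_i)\sum_{k<i}\pi_{ik}\kappa_{ik}+C\lambda^2\omega(\zeta_i).\end{aligned}$$
The terms containing $B'(\zeta_i)$ cancel by the definition of $\gamma_i$. The constant $C$ depends only on the Runge–Kutta method. Since $\sum_k\pi_{ik}\kappa_{ik}>0$, the right side is at most $B(\zeta_i)$ for $\lambda\le\lambda_0$.

The numerical solution is therefore a sharp front at every time level. Choose $j$ with $|\xi_j|\le\frac12$. By (5.1),
$$\sum_{i\le j}u_i+\sum_{i>j}(1-u_i)=2A_j-\xi_j\le B(\xi_j)+B(-\xi_j)<1.$$
In the original units, the $L^1$ distance to $\mathbf 1_{x>t}$ is at most $\frac32h$ at the time levels, and at most $2h$ between them. Letting $\lambda\to0$ at fixed $h$ and using Fatou's lemma gives the semi-discrete statement.

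### 5.3 A polynomial example

Let $f_0$ be the piecewise affine function with vertices
$$(0,0),\quad(0.07,\,0.53),\quad(0.6,\,0.55),\quad(0.65,\,0.995),\quad(1,1).$$
It satisfies (1.4) strictly, except at $0$ and $1$. At these points, $f_0'(0)>6$ and $f_0'(1)<\frac1{40}$.

The Bernstein polynomials of $f_0$ have positive derivative on $[0,1]$ and the same endpoint values. They converge to $f_0$ uniformly, and in $C^1$ near $0$ and $1$. So a Bernstein polynomial $f$ of large degree satisfies (1.4) and $f(0.6)<0.6$. The jump from $0$ to $1$ then violates the chord condition.

The Bernstein coefficients of $f''$ are positive multiples of the second differences of $f_0$. Ignoring zeros, their signs are $-,+,-$. By Descartes' rule, $f''$ has at most two zeros in $(0,1)$. By Theorem 1, it must change sign at least twice. So $f$ has exactly two inflection points in $(0,1)$. ∎

## 6. Complements

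The shock in Theorem 2 is moving and non-sonic. It persists under $C^1$-small perturbations of the polynomial flux that fix its endpoint values. The following stationary examples are more special, but they can be checked by hand. In each one, all numerical fluxes vanish and the limiting jump violates the chord condition.

1. **Theorem 1 fails for the superbee and monotonized central limiters.** Take $f(u)=-u(u-\frac12)(u-1)$, the Godunov flux, and the sequence $(\dots,0,0,\frac14,1,1,\dots)$. Both limiters give slope $\frac12$ in the middle cell. The states at its edges are $(0,0)$ and $(\frac12,1)$.

2. **Minmod fails for a standard quartic test flux.** Take $f(u)=\frac14(u^2-1)(u^2-4)$, the Godunov flux, and $(\dots,2,2,0,-2,-2,\dots)$. These are the cell averages of Riemann data with the jump at a cell centre. The nontrivial edge states are $(2,1)$ and $(-1,-2)$.

3. **The Lax–Friedrichs flux does not remove the obstruction.** Take $f$ smooth on $[-3,3]$, with $|f'|\le1$, $f(0)=0\ne f'(0)$, and $f(u)=3-|u|$ for $2\le|u|\le3$. Let $g(v,w)=\frac12(f(v)+f(w)+v-w)$. For $(\dots,-3,-3,-1,1,3,3,\dots)$, the nontrivial edge states are $(-3,-2)$, $(0,0)$ and $(2,3)$.

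We have not computed or optimized $\lambda_0$. The proof does not show that Theorem 1 holds up to the full CFL limit for total variation stability.
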